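\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{A short proof of the $L_1$-embeddability of twisted unions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ostrovskii and Randrianantoanina proved that a twisted union of two metrics
embeds into $L_1$ with bounded distortion whenever both metrics and their
minimum do. We give a proof of a few lines, in which no distance in the
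twisted union is ever computed. For twisted unions of hypercubes it lowers
the bound on the distortion from $26.6$ to $4.1$. The same argument works for
an arbitrary joining function, and so replaces their two further embedding
theorems by a single stronger one.

A separate final section shows that the hypothesis on the minimum cannot be
omitted: a union of two isometric copies of subsets of $L_1$ can have
arbitrarily large $L_1$-distortion.
\end{abstract}

\section{Introduction}\label{S:Intro}

This paper concerns an instance of the following question.

\begin{question}\label{Q:Gen}
A metric space is covered by two subsets, each of which embeds well into a
member of some class of spaces. Does the whole space embed well into a member
of that class?
\end{question}

\begin{definition}
A map $F$ from a metric space $(X,d)$ into a normed space has
\emph{distortion at most $D$} if, for some $\lambda>0$ and all $u,v\in X$,
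\[d(u,v)\le\lambda\|F(u)-F(v)\|\le D\,d(u,v).\]
We write $c_p(X)$ for the least distortion with which $X$ embeds into a space
$L_p(\mu)$.
\end{definition}

Question~\ref{Q:Gen} has a positive answer for coarse embeddings into Hilbert
space \cite{DG07}, for bilipschitz embeddings into ultrametric spaces
\cite{MN13}, and for bilipschitz embeddings into Hilbert space:

\begin{theorem}[K.~Makarychev, Y.~Makarychev \cite{MM16}]
If $X=A\cup B$, then $c_2(X)\le 7c_2(A)c_2(B)+2c_2(A)+2c_2(B)$.
\end{theorem}

See \cite{CMMV26} for better constants and for unions of many sets. The
corresponding problem for $L_1$ was raised in \cite[Remark 4.2]{MN13}, and a
negative answer was conjectured in \cite[Question 5]{MM16}.

\begin{problem}\label{P:L1}
Is $c_1(A\cup B)$ bounded by a function of $c_1(A)$ and $c_1(B)$?
\end{problem}

A natural place to look for a counterexample is among \emph{twisted unions}.
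These arise from two metrics $d_0,d_1$ on one set $M$ by joining the two
copies of each point with an edge of length $r$ (Definition~\ref{D:Tw}). The
construction originates in the theory of Lipschitz extensions
\cite{Lin64,JLS86,NR17}.

\begin{problem}[Naor \cite{Nao15}; Naor, Rabani {\cite[Remark 18]{NR17}}]
\label{P:Cube}
Do the twisted unions of hypercubes in Example~\ref{E:Cube} have unbounded
$L_1$-distortion?
\end{problem}

They do not, by the following theorem.

\begin{theorem}[Ostrovskii, Randrianantoanina {\cite[Theorem 4.1]{OR21}}]
\label{T:OR}
Let $d_0,d_1$ be metrics on $M$ with $|d_0-d_1|\le2r$ and
$c_1(M,d_i)\le D_i$. Suppose that some $\psi:M\to L_1$ satisfies
\[\min_i d_i(x,y)\le\|\psi(x)-\psi(y)\|\le K\min_i d_i(x,y)
\qquad(x,y\in M).\]
Then the $L_1$-distortion of the $r$-twisted union is bounded in terms of
$D_0$, $D_1$ and $K$.
\end{theorem}

The proof in \cite{OR21} first determines the metric of the twisted union up
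to constants. It then builds a map with four components from a base point and
the truncation theorem of Mendel and Naor \cite{MN15}, and compares the two on
each type of pair. Two more theorems \cite[Theorems 5.1 and 5.2]{OR21} allow
$r$ to vary with the point. Each has its own extra hypothesis, distance lemma
and embedding.

Our aim is to show that the distance lemmas, the base points and the extra
hypotheses are all unnecessary. We keep from \cite{OR21} the idea of adding a
bounded map to $\psi$. Our bounded map is a single random choice of signs on
the whole union, whose two halves are treated as infinitely far apart. The
upper estimate then needs checking only on edges, and the lower estimate only
requires us to exhibit a path. This gives Theorem~\ref{T:OR} in
Section~\ref{S:Const}, with an explicit bound and without the condition
$|d_0-d_1|\le2r$. In Section~\ref{S:Gen} we average the signs over a window of
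scales and obtain the theorem for every joining function. The only fact about
finite subsets of $L_1$ that we quote is their decomposition into cuts.

Section~\ref{S:Lower} is not needed for these proofs. It shows that the one
remaining hypothesis, the existence of $\psi$, cannot be omitted. This answers
Problem~\ref{P:L1} in the negative. The best lower bound previously known to
us for isometrically embeddable $A$ and $B$ is $3$ \cite[Section 6]{OR21}.

\section{Notation and preliminary facts}\label{S:Prelim}

An \emph{$L_1$-metric} on a set $X$ is a function
$\delta(u,v)=\|\Phi(u)-\Phi(v)\|$ with $\Phi:X\to L_1$; it may vanish off the
diagonal. For $f:X\times X\to[0,\infty)$ we write $c_1(X,f)\le K$ if
$f\le\delta\le Kf$ for some $L_1$-metric $\delta$. When $X$ is finite, the
$L_1$-metrics are exactly the sums of cuts
\[\sum_{S\subseteq X}w_S\,|\one_S(u)-\one_S(v)|,\qquad w_S\ge0\]
(see \cite[Chapter 4]{DL97}). In particular they form a closed convex cone.

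Put $\kappa=e/(e-1)$. Since $1-e^{-a}$ is concave and increasing,
\begin{equation}\label{E:exp}
\min\{a,s\}\le\kappa s\,(1-e^{-a/s})\le\kappa\min\{a,s\}
\qquad(0\le a\le\infty,\ s>0).
\end{equation}

For finite $\delta$, the next lemma is a form of Assouad's theorem that
$1-e^{-\delta}$ is an $L_1$-metric (see \cite[Section 9.1]{DL97}), which also
underlies the truncation theorem in \cite{MN15}. We include the proof.

\begin{lemma}\label{L:signs}
Let a finite set $X$ be partitioned into $A_0$ and $A_1$. Let $\delta$ be an
$L_1$-metric on each part, and let $\delta=\infty$ between the parts. For each
$s>0$ there is a random function $\ep_s:X\to\{-1,1\}$ with
\[\E|\ep_s(u)-\ep_s(v)|=1-e^{-\delta(u,v)/s}\qquad(u,v\in X).\]
In particular, $1-e^{-\delta/s}$ is an $L_1$-metric on $X$.
\end{lemma}

\begin{proof}
Expand $\delta$ into cuts on each part, regard the sets that occur as subsets
of $X$, and give $A_0$ the weight $\infty$. Then $\delta(u,v)$ is the total
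weight of the sets separating $u$ from $v$. Select each set $S$ independently
with probability $1-e^{-w_S/s}$. The selected sets divide $X$ into cells, and
$u,v$ share a cell with probability $e^{-\delta(u,v)/s}$. Give each cell an
independent uniform sign.
\end{proof}

The following consequence is used only to apply the main theorem to
hypercubes. With a larger constant it is due to Mendel and Naor \cite{MN15}.

\begin{corollary}\label{C:concave}
Let $\delta$ be an $L_1$-metric on a finite set $M$, and let $\omega$ be
concave and non-decreasing on $[0,\infty)$ with $\omega(0)=0$. Then
$c_1(M,\omega\circ\delta)\le\kappa$.
\end{corollary}

\begin{proof}
Let $0=t_0<\dots<t_m$ be the values of $\delta$, let $a_j$ be the slope of the
chord of $\omega$ over $[t_{j-1},t_j]$, and put $a_{m+1}=0$. Then
$a_j\ge a_{j+1}$ and
$\omega\circ\delta=\sum_{j=1}^m(a_j-a_{j+1})\min\{\delta,t_j\}$. Apply
\eqref{E:exp} and Lemma~\ref{L:signs}, with $A_1=\emptyset$, to each term.
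\end{proof}

\section{Twisted unions of hypercubes and of other spaces}\label{S:Def}

\begin{example}[\cite{JLS86,NR17}]\label{E:Cube}
Let $r>0$, and let $\omega_0,\omega_1$ be concave non-decreasing functions on
$[0,\infty)$ that vanish only at $0$. Take two copies of $\{0,1\}^n$, with the
metrics $\omega_0(\|x-y\|_1)$ and $\omega_1(\|x-y\|_1)$, and join
corresponding points by edges of length $r$. The case used in extension
problems is $\omega_0(t)=t^{1/(2\alpha)}$, $\omega_1(t)=t/r^{2\alpha-1}$, with
$\frac12<\alpha\le1$.
\end{example}

\begin{definition}[\cite{NR17,OR21}]\label{D:Tw}
Let $d_0,d_1$ be metrics on a finite set $M$, and let $r:M\to(0,\infty)$. On
$X=M\times\{0,1\}$ consider the \emph{horizontal} edges $(x,i)(y,i)$ of length
$d_i(x,y)$ and the \emph{vertical} edges $(x,0)(x,1)$ of length $r(x)$. With
the shortest path metric $d$, the space $X$ is the \emph{generalized twisted
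union} with \emph{joining function} $r$. If $r$ is constant, it is the
\emph{$r$-twisted union}. The sets $M\times\{i\}$ are its \emph{layers}.
\end{definition}

The definition in \cite{OR21} also requires $|r(x)-r(y)|\le d_0(x,y)+d_1(x,y)$
and
\begin{equation}\label{E:compat}
|d_0(x,y)-d_1(x,y)|\le r(x)+r(y).
\end{equation}
Under \eqref{E:compat} an excursion into the other layer never shortens a
path, so the layers are isometric to $(M,d_0)$ and $(M,d_1)$. Our two
embedding theorems use neither condition. With $h=\min\{d_0,d_1\}$, their only
assumption is that there are $K,D\ge1$ and $L_1$-metrics
$\delta_0,\delta_1,\sigma$ on $M$ such that
\begin{equation}\tag{$*$}
d_i\le\delta_i\le Dd_i\quad(i=0,1),\qquad h\le\sigma\le Kh.
\end{equation}
This holds in Theorem~\ref{T:OR}, with $D=\max\{D_0,D_1\}$. We transfer these
metrics to $X$ by setting, for $u=(x,i)$ and $v=(y,j)$,
\[\sigma(u,v)=\sigma(x,y),\qquad
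\delta(u,v)=\begin{cases}\delta_i(x,y)&\text{if }i=j,\\
\infty&\text{if }i\ne j.\end{cases}\]
Then $\sigma$ is an $L_1$-metric on $X$, Lemma~\ref{L:signs} applies to
$\delta$, and $d\le\delta$.

By the triangle inequality, an $L_1$-metric $N$ on $X$ satisfies $N\le Cd$ as
soon as $N(u,v)\le C\ell$ for every edge $uv$ of length $\ell$. For instance,
$\sigma\le Kd$.

\begin{remark}\label{R:inf}
Any distortion bound that holds over all finite subsets $M'$ of an infinite
set $M$ holds over $M$ as well. Indeed, paths are finite, so the metrics of
the twisted unions over $M'$ decrease pointwise to $d$ as $M'$ grows. The
embeddings pass to an ultraproduct, and an ultraproduct of $L_1$-spaces is an
$L_1$-space \cite{Hei80}.
\end{remark}

\section{Embedding twisted unions into $L_1$}\label{S:Const}

The following statement contains Theorem~\ref{T:OR}.

\begin{theorem}\label{T:const}
Assume $(*)$, and let $r>0$ be a constant. Then the $r$-twisted union $X$
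satisfies $c_1(X)\le\max\{K+\kappa D,\,2\kappa\}$.
\end{theorem}

\begin{proof}
By Lemma~\ref{L:signs},
\[N=\sigma+2\kappa r\,\bigl(1-e^{-\delta/(2r)}\bigr)\]
is an $L_1$-metric on $X$. On a horizontal edge of length $\ell$ we have
$N\le\sigma+\kappa\delta\le(K+\kappa D)\ell$, and on a vertical edge
$N=2\kappa r$. Hence $N\le\max\{K+\kappa D,2\kappa\}\,d$.

We can travel from $(x,i)$ to $(y,j)$ through the layer in which $x$ and $y$
are closer, using at most two vertical edges. So $d\le\sigma+2r$. Since also
$d\le\delta$, inequality \eqref{E:exp} gives
$d\le\sigma+\min\{\delta,2r\}\le N$.
\end{proof}

We recover the answer to Problem~\ref{P:Cube}. The bound in
\cite[Corollary 4.3]{OR21} is $26.6$.

\begin{corollary}\label{C:cube}
Let $M\subseteq L_1$, let $r>0$, and let $\omega_0,\omega_1$ be as in
Example~\ref{E:Cube}. The $r$-twisted union of the metrics
$\omega_i(\|x-y\|)$ embeds into $L_1$ with distortion at most
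$\kappa+\kappa^2<4.1$.
\end{corollary}

\begin{proof}
By Remark~\ref{R:inf} we may take $M$ finite. The function
$\min\{\omega_0,\omega_1\}$ is also concave and non-decreasing, so
Corollary~\ref{C:concave} gives $(*)$ with $K=D=\kappa$.
\end{proof}

\section{Embedding generalized twisted unions into $L_1$}\label{S:Gen}

When $r$ varies, we let the scale of the signs at a point follow its distance
to the other layer. That distance is used in a similar way in \cite{MM16}.
Truncation at a variable level was studied for Hilbert space in \cite{BMMM21}
and for trees in \cite{Fil20,CCP23}.

\begin{theorem}\label{T:gen}
Assume $(*)$. For every $r:M\to(0,\infty)$, the generalized twisted union $X$
satisfies $c_1(X)\le20K+3D$.
\end{theorem}

\begin{proof}
For $u=(x,i)$ put
\[R(u)=\min_{z\in M}\bigl(d_i(x,z)+r(z)\bigr),\qquad t(u)=2(K+1)R(u),\qquad
I_u=[t(u)/2,\,t(u)].\]
With the signs from Lemma~\ref{L:signs}, define
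\begin{align*}
\tau(u,v)&=\int_0^\infty
\E\bigl|\one_{I_u}(s)\ep_s(u)-\one_{I_v}(s)\ep_s(v)\bigr|\,ds\\
&=|I_u\triangle I_v|+\int_{I_u\cap I_v}\bigl(1-e^{-\delta(u,v)/s}\bigr)\,ds.
\end{align*}
As an integral of $L_1$-metrics, $\tau$ is an $L_1$-metric, and so is
$N=\sigma+2\kappa\tau$.

Let $uv$ be an edge of length $\ell$. If it is horizontal, then
$|R(u)-R(v)|\le\ell$, so
\[\tau(u,v)\le\tfrac32|t(u)-t(v)|+\int_{I_u}\frac{\delta(u,v)}s\,ds
\le\bigl(3(K+1)+D\ln2\bigr)\ell.\]
If it is vertical, then $R(u),R(v)\le\ell$, so
$\tau(u,v)\le|I_u|+|I_v|\le2(K+1)\ell$. Therefore
$N\le\bigl(K+6\kappa(K+1)+2\kappa D\ln2\bigr)d\le(20K+3D)d$.

Now let $u,v$ be any points, with $t(u)\ge t(v)$, and let $z,w$ attain the
minima defining $R(u),R(v)$. Both copies of $z$ lie within $R(u)$ of $u$, and
both copies of $w$ lie within $R(v)$ of $v$. Let $u',v'$ be the copies of
$z,w$ in the layer where they are closer. Since $\sigma\le Kd$,
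\[d(u',v')\le h(z,w)\le\sigma(u',v')\le KR(u)+\sigma(u,v)+KR(v).\]
Adding $R(u)+R(v)$ gives $d(u,v)\le\sigma(u,v)+t(u)$. On $I_u$, the integrand
defining $\tau(u,v)$ is at least $1-e^{-\delta(u,v)/t(u)}$. Hence, by
$d\le\delta$ and \eqref{E:exp},
\[d(u,v)\le\sigma(u,v)+\min\{\delta(u,v),t(u)\}
\le\sigma(u,v)+2\kappa\tau(u,v)=N(u,v).\qedhere\]
\end{proof}

The remaining embedding results of \cite{OR21} are special cases. Parts (a),
(b) and (c) below contain its Theorem 5.1, Theorem 5.2 and Corollary 5.3. There,
(a) also requires $r$ to be Lipschitz with respect to $h$, and (c) requires
$r$ to be constant. We may take all the constants to be at least $1$.

\begin{corollary}\label{C:old}
Assume \eqref{E:compat}, and write $\bar f(x,y)=\min\{f(x,y),r(x)+r(y)\}$. In
each of the following cases $c_1(X)$ is bounded in terms of the constants
$C_j\ge1$ alone.
\begin{enumerate}
\item[\rm(a)] $c_1(M,\bar d_i)\le C_i$ for $i=0,1$, and $c_1(M,h)\le C_2$.
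\item[\rm(b)] $c_1(M,d_1)\le C_1$, and some $f\ge0$ satisfies
$c_1(M,\bar f)\le C_2$ and $d_0/C_3\le d_1+f\le C_4d_0$.
\item[\rm(c)] $c_1(M,d_i)\le C_i$ for $i=0,1$, and $d_1\le C_2d_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
We check $(*)$.

(a) By \eqref{E:compat} we have $d_i\le\bar d_i+h$, and both summands are at
most $d_i$. Take $D=\max\{C_0,C_1\}+C_2$ and $K=C_2$.

(b) We have $d_0\le C_3(d_1+\bar f)\le C_3C_4d_0$; where $\bar f\ne f$, the
first inequality comes from \eqref{E:compat}. Also $h\le d_1\le C_4h$. Take
$D=C_3C_4\max\{C_1,C_2\}$ and $K=C_1C_4$.

(c) Here $h\le d_1\le C_2h$. Take $D=\max\{C_0,C_1\}$ and $K=C_1C_2$.
\end{proof}

\section{A lower bound on distortion}\label{S:Lower}

We finish by showing that Theorem~\ref{T:OR} fails without $\psi$.

\begin{theorem}\label{T:lower}
There are finite $r$-twisted unions with arbitrarily large $L_1$-distortion in
which $|d_0-d_1|\le2r$ and both layers are isometric to subsets of $L_1$.
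\end{theorem}

The two metrics will be Euclidean up to an additive error, but small along the
vectors of two different orthonormal bases. Let $n\ge32$ be a power of $2$,
and let $H$ be an orthogonal $n\times n$ matrix with entries $\pm n^{-1/2}$.
Write $|\cdot|_q$ for the $\ell_q$-norm. In expectations and probabilities,
$x$ and $y$ denote independent standard Gaussian vectors in $\R^n$.

The next lemma combines the semigroup formula for covariance, used for related
inequalities in \cite{KMS14}, with the estimate behind the uncertainty
principle for pairs of bases \cite{EB02}.

\begin{lemma}\label{L:gauss}
For bounded Lipschitz functions $f,g:\R^n\to\R$,
\[\E|f(x)-f(y)|\le2\,\E|f(x)-g(x)|+4n^{-1/4}J,\]
where $J=\E|\nabla f(x)|_1+\E|H\nabla g(x)|_1$.
\end{lemma}

\begin{proof}
First let $0\le f,g\le1$. Consider the Ornstein--Uhlenbeck semigroup
$P_sf(z)=\E f(e^{-s}z+\sqrt{1-e^{-2s}}\,y)$, and put
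$c_s=e^{-s}/\sqrt{1-e^{-2s}}$. We use the standard facts (see \cite{BGL14})
that $\nabla P_sf=e^{-s}P_s\nabla f$, that $|\nabla P_sf|_2\le c_s$, and that
\[\operatorname{Cov}(f,g)=2\int_0^\infty
\E\langle\nabla P_sf(x),\nabla P_sg(x)\rangle\,ds.\]
For $a=\nabla P_sf(x)$ and $b=\nabla P_sg(x)$ we have
$|\langle a,b\rangle|\le c_s^2$, and also
\[|\langle a,b\rangle|\le|Ha|_\infty|Hb|_1\le n^{-1/2}|a|_1|Hb|_1.\]
The geometric mean of these bounds gives
$2|\langle a,b\rangle|\le n^{-1/4}c_s(|a|_1+|Hb|_1)$. Since
$\E(|a|_1+|Hb|_1)\le e^{-s}J$ and $\int_0^\infty e^{-s}c_s\,ds=1$, we get
$\operatorname{Cov}(f,g)\le n^{-1/4}J$. Now
$\operatorname{Var}f\le\operatorname{Var}(f-g)+2\operatorname{Cov}(f,g)$, so
\begin{equation}\label{E:square}
\E(f(x)-f(y))^2\le2\,\E(f(x)-g(x))^2+4n^{-1/4}J.
\end{equation}

For general $f,g$, fix $\eta>0$ and let
$\phi_t(\alpha)=\min\{1,\max\{0,(\alpha-t)/\eta\}\}$. Then
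$\int_\R\phi_t'(\alpha)\,dt=1$ and
\[|\alpha-\beta|-\eta\le\int_\R(\phi_t(\alpha)-\phi_t(\beta))^2\,dt
\le|\alpha-\beta|.\]
Apply \eqref{E:square} to $\phi_t\circ f$ and $\phi_t\circ g$, integrate over
$t\in\R$, and let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:lower}]
Put $p=n^{-3/4}$ and $r=\sqrt{2\ln(4n^2)}$. Let $\xi_1,\dots,\xi_n$ be
independent $\{0,1\}$-valued variables with mean $p$, and define
\[\|v\|_*=\E\sqrt Z,\qquad\text{where } Z=\sum_{i=1}^n\xi_iv_i^2.\]
This norm is an average of Euclidean seminorms, so it embeds isometrically
into $L_1$. The coordinate vectors satisfy $\|e_i\|_*=p$. For $v\ne0$ and
$a=\sqrt p\,|v|_2$ we have $\E Z=a^2$,
$\operatorname{Var}Z\le a^2|v|_\infty^2$ and $|\sqrt Z-a|\le|Z-a^2|/a$. Hence
\begin{equation}\label{E:norm}
\sqrt p\,|v|_2-|v|_\infty\le\|v\|_*\le\sqrt p\,|v|_2.
\end{equation}
On the convex body $B=\{z:|z|_\infty\le r,\ |Hz|_\infty\le r\}$ consider the
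$L_1$-metrics
\[d_0(z,w)=\|z-w\|_*,\qquad d_1(z,w)=\|H(z-w)\|_*.\]
By \eqref{E:norm}, both lie between $\sqrt p\,|z-w|_2-2r$ and
$\sqrt p\,|z-w|_2$. Thus $|d_0-d_1|\le2r$, and the layers of the $r$-twisted
union over any subset of $B$ embed isometrically into $L_1$.

Suppose that the twisted unions over all finite subsets of $B$ have
$L_1$-distortion at most $C$. By Remark~\ref{R:inf}, some
$\Phi:B\times\{0,1\}\to L_1$ satisfies
$d(u,v)/C\le\|\Phi(u)-\Phi(v)\|\le d(u,v)$. Let $Q$ be the Euclidean nearest
point projection onto $B$, and put $F(z)=\Phi(Qz,0)$ and $G(z)=\Phi(Qz,1)$.
These maps are bounded and $1$-Lipschitz for $|\cdot|_2$, and $\|F-G\|\le r$
everywhere.

Let $T:L_1\to\ell_1^m$ be a linear contraction. The maps $TF$ and $TG$ are
differentiable almost everywhere. The derivatives of $TF$ along the vectors
$e_i$, and of $TG$ along the rows of $H$, have norm at most $p$ in the
interior of $B$ and at most $1$ elsewhere. The vector $x$ misses the interior
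of $B$ with probability at most $4ne^{-r^2/2}=1/n$. Summing
Lemma~\ref{L:gauss} over the $m$ coordinates gives
\[\E\|TF(x)-TF(y)\|\le2r+4n^{-1/4}\cdot2n\,(p+1/n)\le2r+16.\]
The range of $F$ is compact, so by averaging over the cells of a suitable
finite partition we can choose $T$ to preserve the distances in it up to any
additive error. Therefore $\E\|F(x)-F(y)\|\le2r+16$.

On the other hand, $|x-y|_2^2$ has mean $2n$ and variance $8n$. So with
probability at least $1-10/n\ge\frac12$ we have $x,y\in B$ and
$|x-y|_2\ge\sqrt n$, and then $\|F(x)-F(y)\|\ge(n^{1/8}-2r)/C$. It follows
that
\[C\ge\frac{n^{1/8}-2r}{4r+32},\]
which tends to infinity with $n$.
\end{proof}

\begin{thebibliography}{CMMV26}
\small

\bibitem[BMMM21]{BMMM21} A.~Backurs, S.~Mahabadi, K.~Makarychev,
Y.~Makarychev, Two-sided Kirszbraun theorem, \emph{Proc. 37th Symposium on
Computational Geometry}, 2021.

\bibitem[BGL14]{BGL14} D.~Bakry, I.~Gentil, M.~Ledoux, \emph{Analysis and
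Geometry of Markov Diffusion Operators}, Springer, 2014.

\bibitem[CMMV26]{CMMV26} D.~Chakarov, S.~Mahabadi, Y.~Makarychev, A.~Vakilian,
Bourgain's theorem for a union of Euclidean metric spaces, arXiv:2611.08546.

\bibitem[CCP23]{CCP23} M.~Charikar, S.~Compton, C.~Pabbaraju, Embedding
probability distributions into low dimensional $\ell_1$: tree Ising models via
truncated metrics, arXiv:2312.02435.

\bibitem[DG07]{DG07} M.~Dadarlat, E.~Guentner, Uniform embeddability of
relatively hyperbolic groups, \emph{J. Reine Angew. Math.} 612 (2007), 1--15.

\bibitem[DL97]{DL97} M.~Deza, M.~Laurent, \emph{Geometry of Cuts and Metrics},
Springer, 1997.

\bibitem[EB02]{EB02} M.~Elad, A.~M.~Bruckstein, A generalized uncertainty
principle and sparse representation in pairs of bases, \emph{IEEE Trans.
Inform. Theory} 48 (2002), 2558--2567.

\bibitem[Fil20]{Fil20} A.~Filtser, A face cover perspective to $\ell_1$
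embeddings of planar graphs, arXiv:1903.02758.

\bibitem[Hei80]{Hei80} S.~Heinrich, Ultraproducts in Banach space theory,
\emph{J. Reine Angew. Math.} 313 (1980), 72--104.

\bibitem[JLS86]{JLS86} W.~B.~Johnson, J.~Lindenstrauss, G.~Schechtman,
Extensions of Lipschitz maps into Banach spaces, \emph{Israel J. Math.} 54
(1986), 129--138.

\bibitem[KMS14]{KMS14} N.~Keller, E.~Mossel, A.~Sen, Geometric influences II:
correlation inequalities and noise sensitivity, arXiv:1206.1210.

\bibitem[Lin64]{Lin64} J.~Lindenstrauss, On nonlinear projections in Banach
spaces, \emph{Michigan Math. J.} 11 (1964), 263--287.

\bibitem[MM16]{MM16} K.~Makarychev, Y.~Makarychev, A union of Euclidean metric
spaces is Euclidean, \emph{Discrete Analysis} 2016:14.

\bibitem[MN13]{MN13} M.~Mendel, A.~Naor, Ultrametric skeletons, \emph{Proc.
Natl. Acad. Sci. USA} 110 (2013), 19256--19262.

\bibitem[MN15]{MN15} M.~Mendel, A.~Naor, Expanders with respect to Hadamard
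spaces and random graphs, \emph{Duke Math. J.} 164 (2015), 1471--1548.

\bibitem[Nao15]{Nao15} A.~Naor, \emph{Metric Embeddings and Lipschitz
Extensions}, lecture notes, Princeton University, 2015.

\bibitem[NR17]{NR17} A.~Naor, Y.~Rabani, On Lipschitz extension from finite
subsets, \emph{Israel J. Math.} 219 (2017), 115--161.

\bibitem[OR21]{OR21} M.~I.~Ostrovskii, B.~Randrianantoanina, On
$L_1$-embeddability of unions of $L_1$-embeddable metric spaces and of twisted
unions of hypercubes, arXiv:2104.07828.

\end{thebibliography}

\end{document}
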